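\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cost}{\mathrm{Cost}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\MET}{\mathrm{MET}}
\newcommand{\EM}{\mathrm{EM}}
\newcommand{\EMD}{\mathrm{EMD}}
\newcommand{\Ex}{\mathbb{E}}

\title{Tight Bounds for Simultaneous Nearest Neighbor Search and $0$-Extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Simultaneous Nearest Neighbor Search (SNN), $k$ queries arrive together with a compatibility graph. Each query must be labeled by a nearby data point, and adjacent queries should receive nearby labels. Indyk, Kleinberg, Mahabadi and Yuan proposed discarding all data points except the nearest neighbors of the queries. They showed that the resulting loss, called the pruning gap, is between $\Omega(\sqrt{\log k})$ and $O(\log k/\log\log k)$.

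In this paper we show that the pruning gap is $\Theta(\log k/\log\log k)$. More generally, for graphs of pseudoarboricity $r$ and metrics of doubling dimension $\delta$ it is $\Theta(\min\{\log k/\log\log k,\,r,\,\delta\})$, over the whole range of the three parameters.

The same construction shows that the metric and earthmover relaxations of $0$-extension with $k$ terminals both have integrality gap $\Theta(\log k/\log\log k)$. The best previous lower bound was $\Omega_\eps(\log^{1-\eps}k)$ for each fixed $\eps>0$. It follows that, under the Unique Games Conjecture, the approximation ratio of Fakcharoenphol, Harrelson, Rao and Talwar is optimal up to a constant factor.
\end{abstract}

\section{Introduction}

The \emph{Simultaneous Nearest Neighbor Search} (SNN) problem of Indyk, Kleinberg, Mahabadi and Yuan~\cite{IKMY} is the following. A set $P$ of points in a metric space, called \emph{labels}, is known in advance. Given queries $Q=\{q_1,\dots,q_k\}$ and a graph $G$ on $Q$, we want labels $p_1,\dots,p_k\in P$ minimizing
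\begin{equation}\label{eq:cost}
\sum_{i=1}^k \dist(q_i,p_i)+\sum_{(q_i,q_j)\in E(G)}\dist(p_i,p_j).
\end{equation}
The second sum asks for consistent answers to related queries, such as neighboring patches of an image.

Usually $P$ is far larger than $Q$, so it is natural to shrink $P$ before optimizing. The \emph{Independent Nearest Neighbors} (INN) algorithm of~\cite{IKMY} keeps just the nearest label of each query. An earlier heuristic for super-resolution~\cite{FJP} keeps the sixteen nearest. The factor by which INN can increase the optimum of~\eqref{eq:cost} is its \emph{pruning gap}. The main theorem of~\cite{IKMY} bounds this gap by $O(\log k/\log\log k)$ in general, by $O(\delta)$ for $\delta$-padded decomposable metrics, and by $O(r)$ for graphs of pseudoarboricity $r$. Its lower bounds are $\Omega(\sqrt{\log k})$, and $\Omega(r)$ in the range $r\le\sqrt{\log k}$.

The bounds in terms of $k$ come from the $0$-extension problem~\cite{Karzanov} and its two standard linear programs, the metric relaxation and the stronger earthmover relaxation. With $k$ terminals, both have integrality gap $O(\log k/\log\log k)$, by a result of Fakcharoenphol, Harrelson, Rao and Talwar~\cite{FHRT}, who asked for the true values. A lower bound of $\Omega(\sqrt{\log k})$ was proved by C\u{a}linescu, Karloff and Rabani~\cite{CKR} for the first relaxation, and by Karloff, Khot, Mehta and Rabani~\cite{KKMR} for the second. Schwartz and Tur~\cite{ST} obtained $\Omega(\log^{2/3}k)$ for the metric relaxation. Recently Chen and Zhu~\cite{CZ} obtained $\Omega_\eps(\log^{1-\eps}k)$ for both relaxations, for each fixed $\eps>0$. Theirs is the work closest to ours.

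\subsection{Our results}

We determine the pruning gap up to a constant factor. For at most $k$ queries, pseudoarboricity at most $r$, and $\delta$-padded decomposable metrics, it equals
\[
\Theta\Big(\min\Big\{\frac{\log k}{\log\log k},\ r,\ \delta\Big\}\Big),
\]
and the same is true when $\delta$ bounds the doubling dimension (Theorem~\ref{thm:main}). The upper bound is that of~\cite{IKMY}, and our contribution is the lower bound. It holds for simple unweighted compatibility graphs. We also show that keeping more labels does not improve the dependence on $k$: the bound $\Omega(\log k/\log\log k)$ applies to every rule that picks a bounded list of labels for each query separately (Corollary~\ref{cor:lists}).

For $0$-extension, we show that both relaxations have integrality gap $\Theta(\log k/\log\log k)$ (Theorem~\ref{thm:zero}). By the reduction of Manokaran, Naor, Raghavendra and Schwartz~\cite{MNRS}, this is also the approximation threshold of the problem under the Unique Games Conjecture (Corollary~\ref{cor:ugc}).

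\subsection{Our techniques}

All the results follow from one bounded-degree graph on $2^{O(h\log h)}$ vertices, equipped with a metric. We show that a map from this graph to itself must separate the endpoints of many edges, or stretch the average edge by $\Omega(h)$, or move the average vertex very far.

The graph is the last in a tower of random graphs, and several ingredients of the analysis are known. Random extensions of one graph by another were introduced for this problem in~\cite{ST}. Small subsets of random graphs are sparse, and hence can be approximated by random forests~\cite{ALNRRV,CMM,MN}. Chen and Zhu~\cite{CZ} use a tower of extensions with a constant number of levels. They prove sparsity for sets with few vertices in each fiber, derive random partitions from it, and treat crowded fibers one level down. They then show, level by level, that a cheap solution is nearly constant on larger and larger pieces. Lemmas~\ref{lem:sparse}, \ref{lem:partition} and~\ref{lem:step}(iii) below are versions of these steps. Our earthmover solution, like theirs, is built from uniform distributions on fibers.

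The tight bound needs $\Theta(\log h)$ levels and no loss that grows with their number. Two new ingredients achieve this.

The first is the shape of the tower. In~\cite{ST,CZ} each level has its own edges, so the levels must share the total edge weight, while a solution may choose to pay at one level only. We instead replace every \emph{edge} by an expanding bundle of paths of length three, as in the spaces of Laakso~\cite{Laakso} and Cheeger and Kleiner~\cite{CK}, and we attach the bundles by random matchings. All edges of the final graph have the same weight, and each of them takes part in every level.

The second is an induction in which errors do not accumulate. We call a fiber \emph{collapsed} if the map concentrates it at the appropriate scale. We show that a collapsed fiber can be adjacent to a non-collapsed one only across an expensive part of the graph. By expansion, the excess cost of these parts pays for all the collapsed parts of a bundle whose ends are not collapsed. The same lower bound, with the same constant, therefore passes from each level to the next.

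\section{Definitions and Preliminaries}

All metric spaces are finite, logarithms are to base $2$, and $[h]=\{1,\dots,h\}$. Graphs may have parallel edges unless they are called simple. Constants in $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$ are absolute.

\begin{definition}
An \emph{SNN instance} $(Q,G,P)$ consists of subsets $Q,P$ of a metric space $(X,\dist)$ and a graph $G$ on $Q$. The minimum of~\eqref{eq:cost} over all labelings from $P$ is denoted by $\cost(Q,G,P)$.
\end{definition}

\begin{definition}
A graph has \emph{pseudoarboricity} at most $r$ if it has an orientation with all out-degrees at most $r$.
\end{definition}

\begin{definition}
A metric space has \emph{doubling dimension} at most $\delta$ if, for all $R$, each ball of radius $R$ is contained in a union of at most $2^\delta$ balls of radius $R/2$. It is \emph{$\delta$-padded decomposable} if, for all $R>0$, it has a random partition into sets of diameter at most $R$ that separates any two points $x,y$ with probability at most $\delta\,\dist(x,y)/R$.
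\end{definition}

\noindent A space of doubling dimension $\delta$ is $O(\delta)$-padded decomposable~\cite{GKL}.

We also use Edmonds' description of the forest polytope~\cite{Edmonds}, in the following form. Suppose that every nonempty vertex set $U$ of a graph spans at most $(1+\eta)(|U|-1)$ edges. Then the graph has a random spanning forest that contains each edge with probability $1/(1+\eta)$.

\subsection{$0$-Extension Problem}\label{ss:zero}

An instance of $0$-extension is a graph with edge weights $w\ge 0$, a subset $T$ of its vertices called terminals, and a metric $\rho$ on $T$. We write $\OPT$ for the minimum of $\sum_{xy}w_{xy}\,\rho(f(x),f(y))$ over maps $f$ from the vertices to $T$ that fix $T$.

The value $\MET$ of the \emph{metric relaxation} is the minimum of $\sum_{xy}w_{xy}\,\rho'(x,y)$ over semimetrics $\rho'$ on the vertices that extend $\rho$. For distributions $\mu,\nu$ on $T$, let $\EMD(\mu,\nu)$ be the least expected $\rho$-distance under a coupling of $\mu$ and $\nu$. We identify a point with the distribution concentrated on it. The value $\EM$ of the \emph{earthmover relaxation}~\cite{CKNZ} is the minimum of $\sum_{xy}w_{xy}\,\EMD(\mu_x,\mu_y)$ over distributions $\mu_x$ on $T$ with $\mu_t=t$ for all $t\in T$. We have
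\begin{equation}\label{eq:fhrt}
\MET\le\EM\le\OPT\le O\Big(\frac{\log|T|}{\log\log|T|}\Big)\cdot\MET,
\end{equation}
where the last inequality is the theorem of~\cite{FHRT}.

Manokaran et al.~\cite{MNRS} proved the following under the Unique Games Conjecture. If some instance with $k$ terminals has $\OPT/\EM>\beta\ge1$, then it is NP-hard to approximate $0$-extension with $k$ terminals within a factor $\beta$.

\section{Independent Nearest Neighbors Algorithm}

Given an instance $(Q,G,P)$, the INN algorithm finds a nearest neighbor $\hat p_i\in P$ of each query $q_i$, and then optimizes~\eqref{eq:cost} over the label set $\hat P=\{\hat p_1,\dots,\hat p_k\}$.

\begin{definition}
The \emph{pruning gap} of an instance of positive cost is $\cost(Q,G,\hat P)/\cost(Q,G,P)$. Let $\alpha(k,r,\delta)$ be its supremum over instances with at most $k$ queries, a graph of pseudoarboricity at most $r$, and a $\delta$-padded decomposable metric.
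\end{definition}

In this section we state our main theorem and the lemma behind it. Section~\ref{ss:gap} derives the theorem from the lemma, and Section~\ref{ss:int} derives the results on $0$-extension. The lemma itself is proved in Section~\ref{sec:lower}.

\begin{theorem}\label{thm:main}
For all $k\ge16$, $r\ge1$ and $\delta\ge1$,
\[
\alpha(k,r,\delta)=\Theta\Big(\min\Big\{\frac{\log k}{\log\log k},\ r,\ \delta\Big\}\Big).
\]
The same holds if $\delta$ bounds the doubling dimension instead, and if the graphs are required to be simple. In particular, the pruning gap of INN with $k$ queries is $\Theta(\log k/\log\log k)$.
\end{theorem}

\begin{lemma}\label{lem:main}
There is a constant $c>0$ such that the following holds for every sufficiently large integer $h$. There are a loopless graph $H=(V,E)$ with all degrees between $1$ and $24$, and an integer-valued metric $d$ on $V$, with the properties below. Here $\rho(x,y)=d(x,y)+h\cdot\mathbf 1[x\ne y]$, and $\EMD$ is taken with respect to $\rho$.
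\begin{enumerate}
\item[(a)] $\log|V|=O(h\log h)$.
\item[(b)] $\sum_{xy\in E}d(x,y)\le 2|E|$.
\item[(c)] $(V,d)$ has doubling dimension $O(h)$, and its balls of radius $4h$ have $2^{O(h)}$ points.
\item[(d)] There are distributions $\mu_x$ on $V$ such that
\[
\sum_{xy\in E}\EMD(\mu_x,\mu_y)+\frac1{h^2}\sum_{x\in V}\EMD(x,\mu_x)\le 13|E|.
\]
\item[(e)] Every map $f:V\to V$ satisfies
\[
\sum_{xy\in E}\rho(f(x),f(y))+\frac1{h^2}\sum_{x\in V}d(x,f(x))\ge c\,h\,|E|.
\]
\end{enumerate}
\end{lemma}

\subsection{The pruning gap}\label{ss:gap}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The three upper bounds are in~\cite[Theorem 3.2]{IKMY}. For the lower bound we place the queries at pendant points, as in~\cite{CKR,IKMY}.

Take $H$ and $d$ from Lemma~\ref{lem:main}. Let $Q=V\times[h]$ and $P=X=V\cup Q$. Extend $d$ to a metric $\dist$ on $X$ by attaching each $(x,a)$ to its \emph{base point} $x$ by an edge of length $h$. Let $G$ be the simple graph that joins $(x,a)$ to $(y,a')$ whenever $x$ and $y$ are adjacent in $H$. Each query is its own nearest neighbor, so $\hat P=Q$.

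Label every query by its base point. By (b) and $|V|\le2|E|$, this gives
\[
\cost(Q,G,P)\le h^2|V|+2h^2|E|\le4h^2|E|.
\]
Now consider any labeling from $\hat P$. Choose $a_x\in[h]$ independently and uniformly for all $x\in V$, and let $f(x)$ be the base point of the label of $(x,a_x)$. The distance between two points of $Q$ is at least the $\rho$-distance between their base points, and edges of $H$ have multiplicity at most $24$. By (e), the labeling therefore costs at least
\[
\Ex\Big[h\sum_{x\in V}d(x,f(x))+\frac{h^2}{24}\sum_{xy\in E}\rho(f(x),f(y))\Big]\ge\frac{c\,h^3|E|}{24}.
\]
So the pruning gap of this instance is at least $ch/96$.

The instance has $2^{O(h\log h)}$ queries, and $G$ has maximum degree, hence pseudoarboricity, at most $24h$. To bound the doubling dimension, consider a ball of radius $R$ in $X$. Its base points lie in a $d$-ball of radius $R$. If $R\le4h$, the ball has $2^{O(h)}$ points by (c). Otherwise, cover the base points by $2^{O(h)}$ $d$-balls of radius $R/4$. Each of these, together with its pendant points, lies in a ball of radius $R/4+h\le R/2$. Thus $X$ has doubling dimension $O(h)$ and is $O(h)$-padded decomposable.

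Given $k,r,\delta$, put $h=\lfloor c'\min\{\log k/\log\log k,r,\delta\}\rfloor$. For a small enough constant $c'>0$ the instance meets all three constraints. If this $h$ is too small for Lemma~\ref{lem:main}, then the minimum is $O(1)$, and a two-point instance with gap $1$ suffices.
\end{proof}

The hard instance can be hidden from any rule that looks at one query at a time.

\begin{corollary}\label{cor:lists}
For every sufficiently large $k$ and every $t\ge1$ there is a metric space $P$ with the following property. Assign to each $q\in P$ an arbitrary nonempty list $\Lambda(q)\subseteq P$ of at most $t$ labels. Then some instance $(S,G,P)$ of positive cost, with $S\subseteq P$ and $|S|\le k$, satisfies
\[
\cost\Big(S,G,\bigcup_{q\in S}\Lambda(q)\Big)\ge\Omega\Big(\frac{\log k}{\log\log k}\Big)\cdot\cost(S,G,P).
\]
\end{corollary}

\begin{proof}
Let $(Q,G,X)$ be the instance above, with $|Q|\le k$ and $h=\Theta(\log k/\log\log k)$. Put $M=\cost(Q,G,Q)$, and let $D$ be the diameter of $X$. Take a connected $|Q|$-uniform hypergraph on a set $W$, with girth greater than $2M+D$ and more than $t|W|$ hyperedges. (Uniform hypergraphs with arbitrarily large girth and chromatic number exist~\cite{EH}, and a color-critical subhypergraph is connected and has large minimum degree.) For each hyperedge $S$ take a copy $X_S$ of $X$, viewed as a complete graph with edge lengths, and identify its copy of $Q$ with $S$. Let $P$ be the union of these graphs, with the shortest-path metric.

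The sets $X_S\setminus S$ are disjoint, so for some $S$ the set $X_S\setminus S$ misses $\bigcup_{q\in W}\Lambda(q)$. Use this $S$ as the query set. Clearly $\cost(S,G,P)\le\cost(Q,G,X)$. It remains to show that a labeling from the lists cannot cost less than $M$.

Suppose that one does. Then each label $p$ it uses is joined to a point $g(p)\in S$ by a path of length less than $M$ that avoids the edges of $X_S$. Set $g(p)=p$ for $p\in S$. We claim that the distance from $g(p)$ to $g(p')$ within $X_S$ is at most the distance from $p$ to $p'$ in $P$. We may assume that the latter is less than $D$. A shortest path from $p$ to $p'$ then extends to a walk from $g(p)$ to $g(p')$ of length less than $2M+D$. All edges have length at least $1$, so by the girth bound every excursion of this walk outside $X_S$ returns to its starting point. Deleting the excursions leaves a walk in $X_S$ made of edges of the shortest path, which proves the claim. Applying $g$ now gives a labeling of $(Q,G,Q)$ of cost less than $M$, a contradiction.
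\end{proof}

\subsection{Integrality gaps for $0$-extension}\label{ss:int}

\begin{theorem}\label{thm:zero}
Over $0$-extension instances with $k$ terminals, the suprema of $\OPT/\MET$ and of $\OPT/\EM$ are both $\Theta(\log k/\log\log k)$.
\end{theorem}

\begin{proof}
By~\eqref{eq:fhrt} it is enough to bound $\OPT/\EM$ from below. Apply Lemma~\ref{lem:main} with $h=\Theta(\log k/\log\log k)$ such that $|V|\le k$. Let the terminals be a disjoint copy of $(V,\rho)$. Give weight $1$ to the edges of $H$, and join each $x\in V$ to its copy by an edge of weight $h^{-2}$. Then $\EM\le13|E|$ by (d), and $\OPT\ge ch|E|$ by (e) since $\rho\ge d$. To have exactly $k$ terminals, add isolated terminals so distant that no optimal solution uses them.
\end{proof}

Together with the theorem of~\cite{MNRS} quoted in Section~\ref{ss:zero}, this gives the following.

\begin{corollary}\label{cor:ugc}
Assume the Unique Games Conjecture. There is a constant $c''>0$ such that, for every sufficiently large fixed $k$, it is NP-hard to approximate $0$-extension with $k$ terminals within a factor $c''\log k/\log\log k$.
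\end{corollary}

\noindent A proof of the conjecture has recently been announced~\cite{UGT}. No other result of this paper depends on the conjecture.

\section{Lower bound}\label{sec:lower}

In this section we prove Lemma~\ref{lem:main}. Throughout, $h$ is sufficiently large, $m$ is the least integer with $3^m\ge h^2$, and
\[
N=2^h,\qquad F=12N,\qquad \ell_j=3^{m-j},\qquad b=\lfloor h/100\rfloor,\qquad \eta=1040/h.
\]
In a graph of maximum degree $24$,
\begin{equation}\label{eq:ball}
\text{a ball of radius $b$ has at most $24^{b+1}\le N^{0.05}$ vertices.}
\end{equation}

\subsection{The graph}

We build directed graphs $H_0,\dots,H_m$ and take $H=(V,E)=H_m$. Directions are ignored when we speak of distance, degree or connectivity. The graph $H_0$ is a single edge $e_0=(o,o')$.

The vertex set of $H_j$ is a disjoint union of \emph{blocks} of $N$ vertices. Each vertex $u$ of $H_{j-1}$ contributes twelve blocks, whose $F$ vertices are the \emph{copies} of $u$. Each edge $e=(u,v)$ of $H_{j-1}$ contributes two blocks $L_e,R_e$ and $36$ perfect matchings, to be chosen below:
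\begin{itemize}
\item one from each of the twelve blocks of $u$ to $L_e$;
\item twelve from $L_e$ to $R_e$;
\item one from $R_e$ to each of the twelve blocks of $v$.
\end{itemize}
These $3F$ edges are the \emph{children} of $e$. They form the \emph{gadget} $\Gamma_e$, and the subgraph on $L_e\cup R_e$ is its \emph{core}. Core vertices have in-degree and out-degree $12$, and copies inherit their degrees. So all out-degrees are at most $12$, and all degrees lie between $1$ and $24$. Also $|V|\le2|E|=2(3F)^m$, which proves~(a).

\paragraph{Fibers and cells.}
The \emph{fiber} $\Phi(u)\subseteq V$ of a vertex $u$ of $H_i$ consists of its $F^{m-i}$ iterated copies. The \emph{cell} $E_e\subseteq E$ of an edge $e=(u,v)$ of $H_i$ consists of its $(3F)^{m-i}$ descendants. Pairing incoming with outgoing edges at the core vertices splits $\Gamma_e$ into $F$ paths of length three, which match the copies of $u$ with the copies of $v$. By induction,
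\begin{equation}\label{eq:paths}
\text{$E_e$ splits into $F^{m-i}$ directed paths of length $\ell_i$ that match $\Phi(u)$ bijectively with $\Phi(v)$.}
\end{equation}

\paragraph{Projections and clouds.}
Let $\bar H_j$ be $H_j$ with every edge subdivided into $\ell_j$ unit edges. There is a graph homomorphism $\bar H_j\to\bar H_{j-1}$ that sends the copies of $u$ to $u$ and the three layers of children of $e$ onto the three thirds of $e$. Composing these gives $\pi_j:H\to\bar H_j$. For $x\in V$, let $[x]_j$ be the vertex of $H_j$ nearest to $\pi_j(x)$ in $\bar H_j$. It is unique because $\ell_j$ is odd.

The \emph{cloud} of a vertex $u$ of $H_{j-1}$ consists of its copies, the blocks $L_e$ for edges leaving $u$, and the blocks $R_e$ for edges entering $u$. The clouds partition $V(H_j)$ into sets of size at most $36N$. The vertex $[x]_j$ lies in the cloud of $[x]_{j-1}$, and adjacent vertices of $H_j$ lie in the clouds of equal or adjacent vertices.

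\begin{definition}
A core is \emph{expanding} if every set $A$ of at most $N/2$ vertices on either side has at least $5|A|/4$ neighbors on the other side. For $j\ge1$, a subset of $V(H_j)$ is \emph{$t$-thin} if it has at most $t$ vertices in each cloud. A vertex of $H_j$ is \emph{bad} if it lies in an $N^{0.8}$-thin set $U$ such that $H_j[U]$ is connected and has more than $(1+\eta)(|U|-1)$ edges. An edge is \emph{bad} if it has a bad endpoint.
\end{definition}

\begin{lemma}\label{lem:sparse}
The matchings can be chosen so that all cores are expanding and, for each $j\ge1$, at most a $24N^{-0.1}$ fraction of the edges of $H_j$ are bad.
\end{lemma}

\begin{proof}
Write $a'=\lfloor5a/4\rfloor$. A core made of twelve independent uniform matchings fails to be expanding with probability at most
\[
2\sum_{a=1}^{N/2}\binom Na\binom N{a'}\Big(\frac{a'}N\Big)^{12a}
\le2\sum_{a\ge1}\Big(\tfrac54\,\mathrm e^{9/4}\,\big(\tfrac58\big)^{39/4}\Big)^a
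\le2\sum_{a\ge1}8^{-a}<\frac12 .
\]
Fix $H_{j-1}$. Choose all matchings of $H_j$ independently and uniformly, and condition each core on being expanding.

Suppose that a fixed vertex $x$ is bad because of a set $U$ of size $s$. Then $s\ge2$, and $U$ spans a tree together with $q=\lfloor\eta(s-1)\rfloor+1$ further edges. Note that $\max\{1,\eta s/2\}\le q\le s$. We count the possible configurations of this kind, regarding each edge as labeled by its matching. At most $24$ matchings meet any block.

To describe the tree, explore it breadth first from $x$. At each vertex record which matchings lead to new vertices, and record the position of each new vertex in its block. This gives at most $2^{24s}N^{s-1}$ choices. To describe the further edges, record at each vertex the matchings in which it is the tail of such an edge, and then record the heads. Since $U$ is thin, this gives at most $2^{24s}N^{0.8q}$ choices.

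A configuration prescribes at most $N^{0.8}\le N/2$ pairs in each matching. Before conditioning, it is therefore present with probability at most $(2/N)^{s-1+q}$. It meets at most $s$ cores, and different cores are independent, so conditioning multiplies this by at most $2^s$. Finally, $N^{0.1q}\ge2^{0.05h\eta s}=2^{52s}$. Hence
\[
\Pr[x\text{ is bad}]\le\sum_{s\ge2}2^{51s}N^{-0.2q}\le\sum_{s\ge2}2^{-s}N^{-0.1}=\tfrac12N^{-0.1}.
\]
The expected number of bad edges is thus at most $12N^{-0.1}|V(H_j)|\le24N^{-0.1}|E(H_j)|$. Fix an outcome within this bound and continue with the next level.
\end{proof}

From now on we fix matchings as in Lemma~\ref{lem:sparse}.

\subsection{The metric}

For $1\le j\le m$, let $\bar H_j^\circ$ be $\bar H_j$ with the middle unit edge of every bad edge deleted. Let $d_j(x,y)\in[0,\infty]$ be the distance between $\pi_j(x)$ and $\pi_j(y)$ in $\bar H_j^\circ$, and define
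\[
d(x,y)=\max_{1\le j\le m}\ \min\{d_j(x,y),\,h\ell_j\}.
\]
This is a maximum of integer-valued semimetrics, and the term $j=m$ separates points. So $d$ is a metric, and its diameter is at most $h\ell_1\le h^3$. Since $\pi_i(x)$ determines $\pi_j(x)$ for all $j\le i$,
\begin{equation}\label{eq:fiber}
\pi_i(x)=\pi_i(y)\quad\Longrightarrow\quad d(x,y)\le h\ell_i/3.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:main}(b)]
An edge of $H$ has $d$-length at most $1$ unless it or one of its ancestors is bad. The ancestor in $H_j$ of a uniformly random edge is uniformly random. So the average length is at most $1+24mN^{-0.1}h^3\le2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}(c)]
Let $B$ be the ball of radius $R$ around $x$. Let $j\in[m]$ be the largest index with $R<h\ell_j$, or $j=0$ if there is none. For every $y\in B$, the vertex $[y]_j$ is within distance $h+1$ of $[x]_j$ in $H_j$, so it takes $2^{O(h)}$ values. Put $i=\min\{j+2,m\}$. Clouds have at most $36N$ vertices, so $[y]_i$ also takes $2^{O(h)}$ values. Given $[y]_i$, there are at most $24\ell_i=O(h^2)$ choices for $\pi_i(y)$. Hence $|\pi_i(B)|=2^{O(h)}$.

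If $i=m$, this says that $|B|=2^{O(h)}$. This case includes $R=4h$, for which $j=m-2$. If $i<m$, then by~\eqref{eq:fiber} points with the same image under $\pi_i$ are within distance $h\ell_{j+1}/9\le R/9$ of each other. In both cases $B$ is covered by $2^{O(h)}$ balls of radius $R/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}(d)]
Choose $i$ with $h\le\ell_i<3h$. For a vertex $u$ of $H_i$, let $\nu_u$ be uniform on $\Phi(u)$. If $\pi_i(x)$ lies $t$ steps along the edge $(u,v)$ of $H_i$, put
\[
\mu_x=(1-t/\ell_i)\,\nu_u+(t/\ell_i)\,\nu_v .
\]
For an edge $(x,y)$ in the cell of $e=(u,v)$ we have $\mu_x-\mu_y=(\nu_u-\nu_v)/\ell_i$. Transport this mass between the ends of the paths in~\eqref{eq:paths}. This shows that $\EMD(\mu_x,\mu_y)$ is at most $h/\ell_i\le1$ plus the average $d$-length of an edge of $E_e$. By (b), the first sum in (d) is at most $3|E|$.

Each $x\in V$ lies on one of the paths in~\eqref{eq:paths} for some edge $(u,v)$ of $H_i$. Let $\lambda_x$ be the $d$-length of that path. By~\eqref{eq:fiber}, both $\Phi(u)$ and $\Phi(v)$ have $d$-diameter at most $h^2$, so $\EMD(x,\mu_x)\le h+h^2+\lambda_x$. The paths partition $E$ and have at most $3h$ vertices each, so $\sum_x\lambda_x\le6h|E|$. Therefore $\sum_x\EMD(x,\mu_x)\le2h^2|V|+6h|E|\le10h^2|E|$.
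\end{proof}

It remains to prove (e). We need an expansion property for the domain of $f$ and a partition property for its range.

\subsection{Expansion of gadgets and cells}

Set $C_0=117$, $C_1=3C_0+3$ and $\gamma=1/(10(C_1+1))$.

\begin{lemma}\label{lem:gadget}
Every real function $\psi$ on the vertices of a gadget $\Gamma_e$ takes a value $a$ such that
\[
\sum_{w\in V(\Gamma_e)}|\psi(w)-a|\le C_0\sum_{ww'\in E(\Gamma_e)}|\psi(w)-\psi(w')|.
\]
\end{lemma}

\begin{proof}
Consider a set of at most $N$ core vertices, with $s$ vertices on one side and $s+t$ on the other, where $t\ge0$. Let $\partial$ be the number of core edges leaving it. Regularity gives $\partial\ge12t$, and expansion gives $\partial\ge s/4-t$. So the size of the set is $2s+t\le8\partial+9t\le9\partial$.

Let $a$ be a median value of $\psi$ on the core. Integrating over the level sets above and below $a$ gives the inequality for the core alone, with constant $9$. Every other vertex $w$ of the gadget is a leaf attached to a core vertex $w'$, and $|\psi(w)-a|\le|\psi(w)-\psi(w')|+|\psi(w')-a|$. Each core vertex has twelve leaves, so the constant $13\cdot9=117$ suffices.
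\end{proof}

\begin{lemma}\label{lem:cell}
Let $e=(u,v)$ be an edge of $H_i$. Suppose that $V$ is colored so that at most a $\gamma/\ell_i$ fraction of the edges of $E_e$ are bichromatic. Then a single color occupies at least $9/10$ of $\Phi(u)$ and at least $9/10$ of $\Phi(v)$.
\end{lemma}

\begin{proof}
We first prove a Poincar\'e inequality whose constant does not depend on the level. Fix $\phi:V\to\mathbb R$. For a vertex $w$ of any $H_j$, let $M(w)$ be the mean of $\phi$ on $\Phi(w)$, and let $\sigma(w)$ be the mean of $|\phi-M(w)|$ on $\Phi(w)$. For an edge $e=(u,v)$ of $H_i$ let
\[
\nabla(e)=F^{-(m-i)}\sum_{xy\in E_e}|\phi(x)-\phi(y)|.
\]
The values of $\nabla$ on the children of $e$ sum to $F\,\nabla(e)$. By~\eqref{eq:paths},
\begin{equation}\label{eq:lip}
|M(u)-M(v)|\le\nabla(e),\qquad|\sigma(u)-\sigma(v)|\le2\nabla(e).
\end{equation}
We show by downward induction on $i$ that
\begin{equation}\label{eq:poincare}
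\max\{\sigma(u),\sigma(v)\}\le C_1\nabla(e).
\end{equation}
For $i=m$ the left side is zero. Let $i<m$, and let $u'$ be a uniformly random copy of $u$. Let $e_1,e_2,e_3$ be the path starting at $u'$ in the splitting of $\Gamma_e$. Apply the induction hypothesis to the edge of this path with the smallest $\nabla$, and move back to $u'$ using~\eqref{eq:lip}. This gives
\[
\sigma(u')\le(C_1/3+2)\big(\nabla(e_1)+\nabla(e_2)+\nabla(e_3)\big),
\]
and hence $\Ex\,\sigma(u')\le(C_1/3+2)\nabla(e)$. Next, Lemma~\ref{lem:gadget} for $\psi=M$, together with~\eqref{eq:lip}, gives
\[
\Ex|M(u')-M(u)|\le2\,\Ex|M(u')-a|\le2C_0\nabla(e).
\]
Adding the two bounds, $\sigma(u)\le(C_1/3+2+2C_0)\nabla(e)=C_1\nabla(e)$. The argument for $v$ is symmetric, so~\eqref{eq:poincare} holds.

Now let $p_1\ge p_2\ge\cdots$ be the frequencies of the colors on $\Phi(u)$. Apply~\eqref{eq:poincare} to the indicator of each color and sum. The values of $\nabla(e)$ add up to at most $2\gamma$, so
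\[
2(1-p_1)\le\sum_t2p_t(1-p_t)\le2C_1\gamma .
\]
At most a $\gamma$ fraction of the paths in~\eqref{eq:paths} contain a bichromatic edge. So the first color has frequency at least $1-(C_1+1)\gamma=9/10$ on both fibers.
\end{proof}

\subsection{Partitioning around thin sets}

Set $C_2=1250$, so that $\eta+2/b\le C_2/h$.

\begin{lemma}\label{lem:partition}
Let $1\le j\le m$, and let $A\subseteq V(H_j)$ be $N^{0.7}$-thin. There is a random partition of $V$ such that:
\begin{enumerate}
\item[(i)] any $x,y\in V$ are separated with probability at most $C_2\,d(x,y)/(h\ell_j)$;
\item[(ii)] if a part contains a point $x$ with $[x]_j\in A$, then $y\mapsto[y]_j$ takes at most $N^{0.05}$ values on that part.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be the set of vertices within distance $b$ of $A$ in $H_j$. By~\eqref{eq:ball} applied to $H_{j-1}$, at most $N^{0.05}$ clouds come within distance $b$ of a given cloud. They contain at most $N^{0.75}$ vertices of $A$. By~\eqref{eq:ball} applied to $H_j$, the set $U$ is therefore $N^{0.8}$-thin.

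Let $H_j^\circ$ be $H_j$ without its bad edges. A connected subgraph of $H_j^\circ[U]$ on $s\ge2$ vertices contains no bad vertex, so it has at most $(1+\eta)(s-1)$ edges. Summing over components, we see that Edmonds' theorem applies to $H_j^\circ[U]$. Form a random set $Z$ of edges of $H_j^\circ$ in three steps.
\begin{enumerate}
\item Choose $t\in[b]$ uniformly. Include the edges whose endpoints are at distances $t$ and $t+1$ from $A$ in $H_j$.
\item Choose a spanning forest of $H_j^\circ[U]$ containing each edge with probability $1/(1+\eta)$. Include the other edges of $H_j^\circ[U]$.
\item Root each tree of the forest and choose $t'\in[b]$ uniformly. Include the forest edges whose endpoint nearer the root has depth congruent to $t'$ modulo $b$.
\end{enumerate}
Each edge belongs to $Z$ with probability at most $\eta+2/b\le C_2/h$. For every edge in $Z$, delete a uniformly random one of its $\ell_j$ unit edges from $\bar H_j^\circ$. Partition the points $x\in V$ according to the component of the remaining graph that contains $\pi_j(x)$.

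Each unit edge of $\bar H_j^\circ$ is deleted with probability at most $C_2/(h\ell_j)$. By a union bound along a shortest path, $x$ and $y$ are separated with probability at most $\min\{1,C_2d_j(x,y)/(h\ell_j)\}$. This gives (i).

Every subdivided edge has lost at most one unit edge. So $\pi_j(y)$ is still connected to $[y]_j$ or to a neighbor of $[y]_j$ in $H_j$. Thus each part corresponds to a component $K$ of $H_j^\circ-Z$, and $[y]_j$ is within distance $1$ of $K$ for all $y$ in the part. For a part as in (ii), $K$ contains a vertex within distance $1$ of $A$. By step 1 it lies in $U$, by step 2 it is a subtree of the forest, and by step 3 its height is at most $b-1$. All the vertices $[y]_j$ therefore lie in one ball of radius $b$, and~\eqref{eq:ball} gives (ii).
\end{proof}

\subsection{The cost of a labeling}

Fix $f:V\to V$. For an edge $e$ of any $H_i$, let $s(e)$ be the average of $\rho(f(x),f(y))$ over $xy\in E_e$. If $i<m$, then $s(e)$ is also the average of $s$ over the children of $e$. Put $\eps=\gamma/(9C_2)$.

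\begin{definition}
An edge $e$ is \emph{cheap} if $s(e)\le\eps h$, and \emph{expensive} otherwise. For $i\le m-1$, a vertex $u$ of $H_i$ is \emph{collapsed} if some set of at most $N^{0.05}$ vertices of $H_{i+1}$ contains $[f(x)]_{i+1}$ for at least half of the points $x\in\Phi(u)$.
\end{definition}

\begin{lemma}\label{lem:step}
Let $e$ be a cheap edge of $H_i$, where $i\le m-1$, and let $u$ be one of its endpoints. Both endpoints of $e$ are collapsed in each of the following cases:
\begin{enumerate}
\item[(i)] $i=m-1$;
\item[(ii)] $u$ is collapsed;
\item[(iii)] $i\le m-2$ and at least half of the copies of $u$ are collapsed.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with a claim. \emph{Let $j\in\{i+1,i+2\}$ with $j\le m$. Suppose that an $N^{0.7}$-thin set $A\subseteq V(H_j)$ contains $[f(x)]_j$ for at least $1/8$ of the points $x\in\Phi(u)$. Then both endpoints of $e$ are collapsed.}

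To prove it, take the random partition of Lemma~\ref{lem:partition}, and color each $x$ by the part containing $f(x)$. The expected fraction of bichromatic edges in $E_e$ is at most
\[
\frac{C_2\,s(e)}{h\ell_j}\le\frac{9C_2\eps}{\ell_i}=\frac\gamma{\ell_i}.
\]
Fix a partition within this bound. By Lemma~\ref{lem:cell}, one part contains $f(x)$ for at least $9/10$ of the fiber of each endpoint. Since $9/10+1/8>1$, this part contains a point $y$ with $[y]_j\in A$. So $[\,\cdot\,]_j$ takes at most $N^{0.05}$ values on it. As $[\,\cdot\,]_j$ determines $[\,\cdot\,]_{i+1}$, the claim follows.

\medskip\noindent\textbf{Case (i).} Color $x$ by $f(x)$. Distinct points have $\rho$-distance at least $h$, so at most an $\eps\le\gamma/\ell_{m-1}$ fraction of $E_e$ is bichromatic. By Lemma~\ref{lem:cell}, $f$ is constant on at least $9/10$ of each of the two fibers.

\medskip\noindent\textbf{Case (ii).} Apply the claim with $j=i+1$ to the set witnessing that $u$ is collapsed.

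\medskip\noindent\textbf{Case (iii).} Let $S\subseteq V(H_{i+2})$ be the union of the witnessing sets of the collapsed copies of $u$. Then $|S|\le12N^{1.05}$, and $[f(x)]_{i+2}\in S$ for at least $1/4$ of the points $x\in\Phi(u)$. Let $A_1$ be the set of vertices of $H_{i+1}$ whose clouds contain more than $N^{0.7}$ vertices of $S$. Let $A_2$ be the part of $S$ outside these clouds. The set $A_2$ is $N^{0.7}$-thin by definition. So is $A_1$, because $|A_1|\le12N^{0.35}$. If $[f(x)]_{i+2}\in S$, then $[f(x)]_{i+1}\in A_1$ or $[f(x)]_{i+2}\in A_2$. One of these alternatives holds for at least $1/8$ of $\Phi(u)$, and the claim applies.
\end{proof}

We can now carry out the induction over levels. Put $c_1=\eps/(1+72C_0)$.

\begin{lemma}\label{lem:induction}
Let $e$ be an edge of $H_i$, where $i\le m-1$. If an endpoint of $e$ is not collapsed, then $s(e)\ge c_1h$.
\end{lemma}

\begin{proof}
We use downward induction on $i$. We may assume that $e$ is cheap, and then $i\le m-2$ by Lemma~\ref{lem:step}(i). Let $W$ be the set of collapsed vertices of the gadget $\Gamma_e$, let $W'$ be the set of its other vertices, and let $p$ be the number of expensive children of $e$.

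By Lemma~\ref{lem:step}(ii), every child joining $W$ to $W'$ is expensive. Applying Lemma~\ref{lem:gadget} to the indicator of $W$ gives $\min\{|W|,|W'|\}\le C_0p$. By Lemma~\ref{lem:step}(iii) we have $|W'|>F/2$, whereas $|W|\le2F+2N\le3F$. Hence $|W|\le6C_0p$, and at most $12|W|\le72C_0p$ children have both endpoints in $W$.

So at least $3F-(1+72C_0)p$ children are cheap and have an endpoint that is not collapsed. The induction hypothesis applies to each of them. Adding the contribution of the expensive children,
\[
3F\,s(e)\ \ge\ p\,\eps h+\big(3F-(1+72C_0)p\big)\,c_1h\ =\ 3F\,c_1h .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}(e)]
The first sum in (e) equals $s(e_0)|E|$. There are two cases.

\medskip\noindent\textbf{Case 1:} $o$ is not collapsed. Then $s(e_0)\ge c_1h$ by Lemma~\ref{lem:induction}.

\medskip\noindent\textbf{Case 2:} $o$ is collapsed, with witnessing set $A\subseteq V(H_1)$. Write $\psi(x)=d(x,f(x))$. For a uniform $x\in\Phi(o)$, the vertex $[x]_1$ is uniform over the $F$ copies of $o$. By~\eqref{eq:ball}, at most $N^{0.1}$ of these copies are within distance $b$ of $A$. So for at least a third of $\Phi(o)$, the vertices $[x]_1$ and $[f(x)]_1$ are at distance at least $b+1$ in $H_1$. For such $x$ we have $d_1(x,f(x))\ge b\ell_1$, and hence $\psi(x)\ge b\ell_1=b\ell_0/3$. Since $|\Phi(o)|=|E|/\ell_0$,
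\[
\sum_{x\in\Phi(o)}\psi(x)\ge b|E|/9 .
\]
Let $x_0,\dots,x_{\ell_0}$ be one of the paths in~\eqref{eq:paths} for $e_0$. By the triangle inequality,
\[
\psi(x_0)\le\frac1{\ell_0}\sum_{t<\ell_0}\psi(x_t)+\sum_{t<\ell_0}\Big(d(x_t,x_{t+1})+d(f(x_t),f(x_{t+1}))\Big).
\]
Sum this over all the paths. Using (b), the bound $\ell_0\ge h^2$, and the fact that out-degrees are at most $12$, we get
\[
\frac{b|E|}9\le\frac{12}{h^2}\sum_{x\in V}\psi(x)+2|E|+s(e_0)|E| .
\]
So the left side of (e) is at least $(b/9-2)|E|/12$.

\medskip
In both cases the left side of (e) is $\Omega(h|E|)$. This completes the proof of Lemma~\ref{lem:main}.
\end{proof}

\end{document}
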